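\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{leftmargin=.8cm,label=\roman*)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\THR}{THR}
\DeclareMathOperator{\TCR}{TCR}
\DeclareMathOperator{\TRR}{TRR}
\DeclareMathOperator{\TR}{TR}
\DeclareMathOperator{\GW}{GW}
\DeclareMathOperator{\KR}{KR}
\DeclareMathOperator{\kr}{kr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tran}{tran}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\K}{\mathrm{K}}
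\newcommand{\W}{\mathrm{W}}
\newcommand{\Lt}{\mathrm{L}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\EM}[1]{\mathrm{H}\underline{#1}}
\newcommand{\gf}{^{\phi\Z/2}}
\newcommand{\tW}{\widetilde{\mathrm{W}}}

\begin{document}
\begin{center}\LARGE{A Geisser-Levine theorem for real K-theory\\ and real TR in characteristic 2}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We compute the hermitian K-groups of every field, and of every regular local ring, of characteristic $2$ in terms of its algebraic K-groups and its Witt ring. For a field, the $2$-adic answer is Milnor-Witt K-theory in one parity and zero in the other. We deduce a solution of Thomason's homotopy limit problem for regular schemes on which $2$ need not be invertible. We also determine the $\Z/2$-equivariant homotopy type of the real topological restriction homology of $F$-finite regular $\F_2$-algebras. It is governed by a Milnor-Witt version of the de Rham-Witt complex.
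\end{abstract}

\section*{Introduction}

Let $k$ be a field of characteristic $2$. At the prime $2$, the algebraic K-theory and the topological restriction homology of $k$ are both described by symbols. Geisser and Levine \cite{GL} prove that $\K^M_q(k)\to\K_q(k)$ has uniquely $2$-divisible kernel and cokernel, and Hesselholt \cite{Hes} proves that $\pi_q\TR(k;2)$ is the de Rham-Witt group $\W\Omega^q_k$.

These spectra have $\Z/2$-equivariant refinements $\KR(k)$ and $\TRR(k;2)$. The ring $\pi_0\KR(k)\gf$ is the Witt ring, and Kato \cite{Kato} shows that the graded ring of its fundamental ideal is $\K^M_\ast(k)/2$. Dotto \cite{Dotto} recently proved the parallel statement for $\TRR$ and the de Rham-Witt complex. Both theorems concern geometric fixed points. They leave open the genuine fixed points, which for $\KR$ carry the K-theory of the orthogonal and symplectic groups. The aim of this paper is to describe these, and in fact the whole equivariant homotopy types.

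For a regular local $\F_2$-algebra $A$, let $\GW^{[n]}_i(A)$ be the homotopy symmetric Grothendieck-Witt groups of \cite{II}, for the $n$-th shift of the usual duality. Let $\W(A):=\Lt^s_0(A)$, which for a field is the Witt ring of symmetric bilinear forms. Let $I$ be the kernel of the rank map $\W(A)\to\Z/2$, and set $I^i=\W(A)$ for $i\leq0$. Duality induces an involution $x\mapsto\bar x$ of $\K_i(A)$, and we define
\[
\K_i(A)^{(n)}:=\{x\in\K_i(A)\ |\ \bar x=(-1)^nx\}.
\]

\begin{theoremA}\label{A}
Let $A$ be a field, or more generally a regular local ring, of characteristic $2$. Sending symbols to Pfister forms defines an isomorphism $\K_i(A)/2\cong I^i/I^{i+1}$, and for all integers $i$ and $n$ there is a natural isomorphism
\[
\GW^{[n]}_i(A)\cong
\begin{cases}
\K_i(A)^{(n)}\times_{I^i/I^{i+1}}I^i& \text{if } i\equiv n \pmod 2,\\
\K_i(A)^{(n)}& \text{if } i\not\equiv n \pmod 2.
\end{cases}
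\]
In the second case the group is uniquely $2$-divisible.
\end{theoremA}

The formula is integral. When $A=k$ is a field, it specialises as follows.
\begin{enumerate}
\item By \cite{HS} and \cite[\S1.3]{III}, the group $\GW^{[0]}_i(k)$ is $\pi_iB\mathrm{Sp}(k)^+$ for $i\geq1$. It is also $\pi_iB\mathrm{O}(k)^+$ for $i\geq3$, where $\mathrm O(k)$ is the stable orthogonal group of hyperbolic quadratic forms. Thus Theorem \ref{A} computes the higher symplectic and orthogonal K-groups of $k$.
\item Milnor-Witt K-theory is the pullback $\K^{MW}_i(k)=\K^M_i(k)\times_{I^i/I^{i+1}}I^i$, see \cite{Morel,Carlier}. For $i\equiv n$ the resulting map $\K^{MW}_i(k)\to\GW^{[n]}_i(k)$ has uniquely $2$-divisible kernel and cokernel. This is the hermitian Geisser-Levine theorem. At the prime $2$, it extends to all even degrees the Matsumoto-Suslin isomorphism $\pi_2B\mathrm{Sp}(k)^+\cong\K^{MW}_2(k)$.
\item If $k$ is perfect then $I=0$, and the result follows from \cite[\S3.1]{III}. For finite fields it goes back to \cite{FP}.
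\end{enumerate}

Thomason's homotopy limit problem \cite{Tho} asks whether hermitian K-theory is $2$-adically the homotopy fixed points of K-theory. Under a finiteness hypothesis, it was solved for fields of characteristic $0$ in \cite{HKO}, and for schemes on which $2$ is invertible in \cite{BKSO}. Without inverting $2$, it was solved in \cite[\S3.1]{III} for perfect fields of characteristic $2$ and for Dedekind rings in global fields. We remove the hypothesis on $2$ for regular schemes of any dimension.

\begin{theoremA}\label{B}
Let $X$ be a regular separated noetherian scheme of finite Krull dimension, with a line bundle $\mathcal L$. Suppose that, for some integer $r$, the residue fields $\kappa$ of $X$ satisfy $\mathrm{vcd}_2(\kappa)\leq r$ in characteristic different from $2$, and $[\kappa:\kappa^2]\leq2^r$ in characteristic $2$. Then for all $n$ the map
\[
\GW^{[n]}(X,\mathcal L)\longrightarrow\K(X)^{h\Z/2}
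\]
is a $2$-adic equivalence. If $X$ is an $\F_2$-scheme, it is an equivalence.
\end{theoremA}

This applies to every regular separated scheme of finite type over $\Z$. The bound on $[\kappa:\kappa^2]$ cannot be dropped, see Remark \ref{rem:sharp}.

Both theorems come from a decomposition of $\Z/2$-spectra, which has a counterpart for $\TRR$. Let $\alpha$ be the sign representation, $\rho=1+\alpha$, and $\EM M$ the Eilenberg-MacLane spectrum of the constant Mackey functor of an abelian group $M$. Let $\kr$ be the connective cover of $\KR$. From now on $\TR$ and $\TRR$ are $2$-typical. An $\F_2$-algebra is $F$-finite if it is a finite module over its subring of squares.

\begin{theoremA}\label{C}
For every $F$-finite regular $\F_2$-algebra $A$ there are equivalences of $\Z/2$-spectra
\[
\TRR^{n+1}(A)\simeq\bigoplus_{q,j\geq0}\Sigma^{q\alpha+j\rho}\EM{\W_{n+1}\Omega^q_A},
\qquad
\TRR(A)\simeq\bigoplus_{q\geq0}\Sigma^{q\alpha}\EM{\W\Omega^q_A}.
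\]
If $A$ is local, there is also an equivalence
$\kr(A)^\wedge_2\simeq\bigoplus_{q\geq0}\Sigma^{q\alpha}\EM{\K_q(A)^\wedge_2}$.
\end{theoremA}

This determines all the $RO(\Z/2)$-graded homotopy groups of these spectra. The equivalences depend on choices, and we do not claim that they are multiplicative. They do have natural consequences. As in \cite{Dotto}, let $J_n$ be the kernel of the restriction map $\pi_0\TRR^{n+1}(A)\gf\to\W_{n+1}(A)/2$. The shifts by $j\rho$ above correspond to the powers of a class $\bar x_n\in\pi_\rho\TRR^{n+1}(\F_2)$.

\begin{theoremA}\label{D}
For every regular $\F_2$-algebra $A$ there are natural isomorphisms $\W_{n+1}\Omega^q_A/2\cong J_n^q/J_n^{q+1}$ and
\[
\pi_{q\alpha}\TRR^{n+1}(A)/(\bar x_n)\ \cong\ \tW_{n+1}\Omega^q_A:=\W_{n+1}\Omega^q_A\times_{J^q_n/J_n^{q+1}}J^q_n .
\]
If $A$ is $F$-finite, then $\pi_{q\alpha}\TRR(A)\cong\tW\Omega^q_A:=\lim_n\tW_n\Omega^q_A$. If $k$ is an $F$-finite field, the trace map induces an isomorphism
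\[
\K^{MW}_q(k)^\wedge_2\cong\ker\big(1-F\colon\tW\Omega^q_k\to\tW\Omega^q_k\big).
\]
\end{theoremA}

For fields, the first isomorphism is the main theorem of \cite{Dotto}. The second shows that the Milnor-Witt de Rham-Witt groups $\tW_{n+1}\Omega^\ast_A$ play for $\TRR$ the role that $\K^{MW}_\ast$ plays for $\KR$. The last is a Milnor-Witt form of the Bloch-Kato-Gabber theorem. We do not give a presentation of $\tW_{n+1}\Omega^\ast_A$ by generators and relations.

For perfect fields, $\TRR$ was computed in \cite{DMP}. Park \cite{Park} constructs filtrations of $\THR$ and $\TCR$ whose graded pieces are suspensions of constant Mackey functors, see also \cite{AKQ}. Kolderup, R\"ondigs and \O stv\ae r \cite{KRO} study a spectral sequence from Milnor-Witt motivic cohomology to hermitian K-theory. Our arguments do not use these filtrations.

The idea of the proofs is that $\kr(\F_2)_{(2)}$ and $\TRR(\F_2)$ are Eilenberg-MacLane spectra, so that all our spectra are $\EM\Z$-modules. Symbols of length $q$ lift to degree $q\alpha$. They therefore define a map out of a sum of spectra $\Sigma^{q\alpha}\EM M$, which is understood non-equivariantly by \cite{GL} and \cite{Hes}. It remains to control its geometric fixed points. For K-theory, in \S\ref{sec:K}, we do this for fields by Kato's theorem, and pass to schemes by localisation and d\'evissage as in \cite{III}. For $\TRR$, in \S\ref{sec:TRR}, we prove a vanishing range by adapting Hesselholt's reduction to polynomial algebras.

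\tableofcontents

\section{Preliminaries on split $\Z/2$-spectra}\label{sec:prelim}

For a genuine $\Z/2$-spectrum $X$, we write $\pi_{a+b\alpha}X=[S^{a+b\alpha},X]^{\Z/2}$, and $\pi^e_\ast X$ for the homotopy groups of the underlying spectrum. Let $\eta$ be the class of degree $-\alpha$ of the inclusion $S^0\to S^\alpha$. There are exact sequences
\begin{equation}\label{les}
\pi_{a+(b+1)\alpha}X\xrightarrow{\ \eta\ }\pi_{a+b\alpha}X\xrightarrow{\res}\pi^e_{a+b}X\longrightarrow\pi_{a-1+(b+1)\alpha}X,
\end{equation}
and inverting $\eta$ gives maps $\Phi\colon\pi_{a+b\alpha}X\to\pi_aX\gf$. We call $X$ Borel complete if $X^{\Z/2}\to X^{h\Z/2}$ is an equivalence.

The homotopy groups of $\EM M$ are the Bredon homology and cohomology groups of the spheres $S^{b\alpha}$. We use the following standard values:
\begin{equation}\label{HM}
\pi_{b\alpha}\EM M=\begin{cases}M/2&b<0\\ M&b=0\\0&b>0\end{cases}
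\qquad\quad
\pi_{a+b\alpha}\EM M=0\quad\begin{array}{l}\text{if }a=-1,\\ \text{or if }a\geq0\text{ and }b>0.\end{array}
\end{equation}
For $b\leq0$, multiplication by $\eta$ on the left-hand groups is the projection or the identity. In particular $2\eta=0$ on every $\EM\Z$-module. The spectrum $\EM M\gf$ is the connective cover of the Tate construction of $M$. Its homotopy groups are $M/2$ in even degrees and the $2$-torsion $M[2]$ in odd degrees. There is a class $u\in\pi_{2-2\alpha}\EM\Z$ which restricts to $1$, with $\pi_\ast\EM\Z\gf=\F_2[u]$. The Borel completion of $\EM M$ is $\EM M[u^{-1}]$, and
\begin{equation}\label{Borel}
\pi_{a+b\alpha}\EM M[u^{-1}]=H^{-a-b}(\Z/2;M\otimes\mathrm{sgn}^{\otimes b}).
\end{equation}

\begin{defn}
A $\Z/2$-spectrum is \emph{split} if it is equivalent to a finite sum $\bigoplus_{q=0}^r\Sigma^{q\alpha}\EM{M_q}$.
\end{defn}

\begin{lemma}\label{lem:split}
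Let $X$ be split and $M_q=\pi^e_qX$. Let $\Fil^q\subset\pi_0X\gf$ be the image of $\pi_{q\alpha}X$ under $\Phi$.
\begin{enumerate}
\item There is a unique isomorphism $M_q/2\cong\Fil^q/\Fil^{q+1}$ which sends $\res(y)$ to $\Phi(y)$ for all $y\in\pi_{q\alpha}X$. Moreover, $(\res,\Phi)$ is an isomorphism
\[\pi_{q\alpha}X\cong M_q\times_{M_q/2}\Fil^q.\]
\item The subgroups $\eta^j\pi_{(q+j)\alpha}X$ form a finite filtration of $\pi_{q\alpha}X$. The map $\res$ identifies its quotients with $M_q,M_{q+1}/2,M_{q+2}/2,\dots$
\end{enumerate}
\end{lemma}

\begin{proof}
Both claims are compatible with direct sums. For a single summand they follow from (\ref{HM}).
\end{proof}

The next lemma produces maps out of split spectra.

\begin{lemma}\label{lem:maps}
Let $X$ be an $\EM\Z$-module.
\begin{enumerate}
\item Every homomorphism $M\to\pi_{q\alpha}X$ is induced by a map of $\EM\Z$-modules $\Sigma^{q\alpha}\EM M\to X$.
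\item Let $M\subset\pi^e_qX$ be a subgroup in the image of $\pi_{q\alpha}X$. Suppose that each element of $M[2]$ has a lift which is killed by $2$. Then there is a homomorphism $s\colon M\to\pi_{q\alpha}X$ such that $\res\circ s$ is the inclusion.
\end{enumerate}
\end{lemma}

\begin{proof}
For i), realise the homomorphism by a map out of $\Sigma^{q\alpha}\mathbb SM$, where $\mathbb SM$ is a Moore spectrum, and use that $\EM\Z\otimes\mathbb SM\simeq\EM M$.

For ii), the preimage of $M$ is an extension of $M$ by $N=\eta\pi_{(q+1)\alpha}X$, and $2N=0$. By hypothesis the extension splits over $M[2]$. Its class therefore lies in the image of $\Ext(2M,N)\to\Ext(M,N)$. This map is zero, since precomposing it with the surjection $\Ext(M,N)\to\Ext(2M,N)$ gives multiplication by $2$.
\end{proof}

Finally, we record two consequences of a vanishing range.

\begin{lemma}\label{lem:range}
Let $X$ be a $\Z/2$-spectrum and $r$ an integer.
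\begin{enumerate}
\item If $\pi_{a+b\alpha}X=0$ whenever $a+b>r$, then $X$ is Borel complete.
\item Suppose that $X$ is connective and that $\pi_{a+b\alpha}X=0$ whenever $a\geq0$ and $b>r$. If $S$ is split, any map $S\to X$ which is an equivalence on underlying spectra is an equivalence.
\end{enumerate}
\end{lemma}

\begin{proof}
The fibre of $X^{\Z/2}\to X^{h\Z/2}$ is $\lim_b(\Sigma^{-b\alpha}X)^{\Z/2}$. Under the hypothesis of i), each tower of homotopy groups is eventually zero.

For ii), let $C$ be the cofibre. It is connective, and $\pi_{a+b\alpha}C$ is independent of $b$ by (\ref{les}). For $a\geq0$ and $b$ large, this group lies between $\pi_{a+b\alpha}X$ and $\pi_{a-1+b\alpha}S$. The first vanishes by hypothesis, and the second by (\ref{HM}).
\end{proof}

\section{Real K-theory in characteristic $2$}\label{sec:K}

\subsection{The real K-theory of fields of characteristic $2$}

We let $\KR(A)$ be the real K-theory spectrum of the perfect complexes over $A$, with the homotopy symmetric Poincar\'e structure. We use the following results.

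\begin{enumerate}[label=(K\arabic*),leftmargin=1.2cm]
\item $\KR(A)$ is a commutative ring $\Z/2$-spectrum, with underlying spectrum $\K(A)$ and geometric fixed points $\Lt^s(A)$. It commutes with filtered colimits of rings, and $\GW^{[n]}_i(A)=\pi_{i-n+n\alpha}\KR(A)$. See \cite{II,IV}.
\item For a field $k$, the ring $\Lt^s_0(k)$ is the Witt ring and $\Lt^s_j(k)=0$ for odd $j$. The spectrum $\KR(\F_2)$ is Borel complete. See \cite[\S1.3, \S3.1]{III}.
\item For a regular local $\F_2$-algebra $A$, the group $\K_q(A)$ has no $2$-torsion. The group $\K_q(A)/2$ is generated by symbols and embeds in $\Omega^q_A$. For a field it is $\K^M_q(A)/2$. See \cite[\S8]{GL}, and \cite{Kerz,Morrow} for general local rings.
\end{enumerate}

The higher K-groups of $\F_2$ are finite of odd order, by Quillen. By (K2) we therefore have $\KR(\F_2)_{(2)}\simeq\EM{\Z_{(2)}}[u^{-1}]$. Thus for every $\F_2$-algebra $A$, the spectrum $\KR(A)_{(2)}$ is an $\EM\Z[u^{-1}]$-algebra, and $\Lt^s_\ast(A)$ is an $\F_2[u^{\pm1}]$-algebra.

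Let $t$ be a unit of $A$. The forms $\langle1\rangle$ and $\langle t\rangle$ are two fixed points of the $\Z/2$-space of invertible $A$-modules. The identity of $A$ is a path between them, and together with its dual it defines an equivariant map out of $S^\alpha$. The underlying loop is $t^{\pm1}$, depending on the orientation, and $\langle t\rangle=\langle t^{-1}\rangle$. We obtain a class
\[
[t]\in\pi_\alpha\KR(A),\qquad\res[t]=\{t\},\qquad\Phi[t]=\langle t\rangle-1 .
\]
The product $[t_1]\cdots[t_q]$ restricts to a symbol, and $\Phi$ sends it to the corresponding Pfister form.

Now let $A$ be a regular local $\F_2$-algebra. For each $q$, choose a set $\mathcal B_q$ of $q$-tuples of units whose symbols form a basis of $\K_q(A)/2$. Let $M_q$ be the free $\Z_{(2)}$-module on $\mathcal B_q$. By Lemma \ref{lem:maps}, the classes $[t_1]\cdots[t_q]$ define a map
\begin{equation}\label{f}
f\colon S[u^{-1}]\longrightarrow\KR(A)_{(2)},\qquad S:=\bigoplus_{q\geq0}\Sigma^{q\alpha}\EM{M_q}.
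\end{equation}
By (K3), $f$ is an equivalence modulo $2$ on underlying spectra. If $A$ is $F$-finite then $\Omega^q_A=0$ for large $q$, so $S$ is split and $S[u^{-1}]$ is Borel complete.

\begin{prop}\label{prop:field}
Let $k$ be a field of characteristic $2$ with $[k:k^2]\leq2^r$. Then $f$ is an equivalence modulo $2$, and $\pi_{a+b\alpha}(\KR(k)/2)=0$ whenever $a+b>r+1$.
\end{prop}

\begin{proof}
We have $M_q=0$ for $q>r$. On the homotopy groups of the geometric fixed points, $f$ is the $\F_2[u^{\pm1}]$-linear map
\[
\bigoplus_{q=0}^r(M_q/2)[u^{\pm1}]\longrightarrow\W(k)[u^{\pm1}]
\]
which sends each element of $\mathcal B_q$ to its Pfister form. By Kato's theorem \cite{Kato}, the Pfister forms of $\mathcal B_q$ are a basis of $I^q/I^{q+1}$. The intersection of the powers of $I$ is zero by the Arason-Pfister theorem, so $I^{r+1}=0$. Hence $f\gf$ is an equivalence, and therefore so is $f/2$. The vanishing range follows from (\ref{Borel}).
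\end{proof}

\subsection{The homotopy limit problem}

For a closed subset $Z$ of a regular noetherian scheme $X$ of finite dimension, let $\KR_Z(X,\mathcal L)$ be the real K-theory of the perfect complexes supported on $Z$, with duality given by $\mathcal L$. We use two theorems of Calm\`es, Harpaz and Nardin \cite{CHN}. The first is localisation: for $Z'\subset Z$ there is a fibre sequence
\[
\KR_{Z'}(X,\mathcal L)\longrightarrow\KR_Z(X,\mathcal L)\longrightarrow\KR_{Z\setminus Z'}(X\setminus Z',\mathcal L).
\]
The second is d\'evissage: if $i\colon Z\to X$ is a closed embedding of regular schemes, then $\KR(Z,i^!\mathcal L)\simeq\KR_Z(X,\mathcal L)$.

\begin{proof}[Proof of Theorem \ref{B}]
Shifting the duality suspends $\KR$ by $1-\alpha$. It therefore suffices to show that $\KR(X,\mathcal L)/2$ is Borel complete. We claim that for every closed subset $Z$ of the locus $X_0$ where $2$ vanishes,
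\begin{equation}\label{supp}
\pi_{a+b\alpha}(\KR_Z(X,\mathcal L)/2)=0\qquad\text{whenever }a+b>r+1.
\end{equation}
We argue by noetherian induction on $Z$. Let $z$ be a generic point of $Z$. Take the filtered colimit of the localisation sequences over the closed subsets $Z'\subset Z$ which do not contain $z$. The colimit of the left terms satisfies (\ref{supp}) by induction, because the bound does not depend on $Z'$. The colimit of the right terms is $\KR_{\{z\}}(\Spec\mathcal O_{X,z},\mathcal L)$. By d\'evissage, this is the real K-theory of the residue field $\kappa(z)$ for a shifted duality. It is thus a suspension of $\KR(\kappa(z))$ by a multiple of $1-\alpha$. Such a suspension does not change $a+b$, so Proposition \ref{prop:field} proves the claim.

By Lemma \ref{lem:range} i), the spectrum $\KR_{X_0}(X,\mathcal L)/2$ is Borel complete. The scheme $X[1/2]$ has an ample family of line bundles and residue fields of bounded $\mathrm{vcd}_2$. Hence $\KR(X[1/2],\mathcal L)/2$ is Borel complete by the main theorem of \cite{BKSO}, and the comparison of models in \cite[Appendix B]{II}. The first statement now follows from localisation.

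The fibre of the homotopy limit map is also the fibre of the map from L-theory to the Tate construction of K-theory. If $X$ is an $\F_2$-scheme, the homotopy groups of these two spectra are modules over $\Lt^s_0(\F_2)=\F_2$. The homotopy groups of the fibre are then killed by $4$ and uniquely $2$-divisible, so they vanish.
\end{proof}

\begin{rem}\label{rem:sharp}
Theorem \ref{B} fails for every field $k$ of characteristic $2$ with $[k:k^2]$ infinite. The map $f$ is still an equivalence on Tate constructions, so $\pi_0\K(k)^{t\Z/2}\cong\prod_qM_q/2$. The image of $I^q$ lies in the factors of index at least $q$, so by Kato's theorem this product is the $I$-adic completion of $\W(k)$. Choose anisotropic $2j$-fold Pfister forms $p_j$ for all $j\geq1$, and suppose that $\sum_jp_j$ converges to the class of a form $w$. For large $N$, the form $w-\sum_{j\leq N}p_j$ lies in $I^{2N+2}$ and has dimension less than $2^{2N+2}$. It is zero by the Arason-Pfister theorem. Comparing $N$ and $N+1$ gives $p_{N+1}=0$, a contradiction. Thus $\W(k)\to\pi_0\K(k)^{t\Z/2}$ is not surjective.
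\end{rem}

\subsection{The hermitian K-groups of regular local rings}

\begin{prop}\label{prop:local}
Let $A$ be an $F$-finite regular local $\F_2$-algebra. The map $f$ of (\ref{f}) is an equivalence modulo $2$, and $f\gf$ is an equivalence. Moreover, $\kr(A)^\wedge_2\simeq\bigoplus_q\Sigma^{q\alpha}\EM{\K_q(A)^\wedge_2}$.
\end{prop}

\begin{proof}
If $A$ is generated by $N$ elements as a module over its squares, then $[\kappa:\kappa^2]\leq N$ for all its residue fields. By Theorem \ref{B}, $f/2$ is a map of Borel complete spectra. It is an underlying equivalence, hence an equivalence. The homotopy groups of the source and target of $f\gf$ are killed by $2$, so $f\gf$ is an equivalence.

If a $\Z/2$-spectrum has connective underlying spectrum, then passing to its connective cover commutes with geometric fixed points. Hence $S$ is the connective cover of $S[u^{-1}]$, and $S\to\kr(A)_{(2)}$ is an equivalence modulo $2$. The last claim follows by completing, since $(M_q)^\wedge_2=\K_q(A)^\wedge_2$.
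\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Popescu's theorem \cite{Pop}, $A$ is a filtered colimit of local rings of smooth $\F_2$-algebras. The isomorphisms constructed below are natural, and all the terms commute with filtered colimits. We may therefore assume that $A$ is $F$-finite.

The maps of the theorem are $\res$ and, when $i\equiv n$, the map $\Phi$ to $\Lt^s_{i-n}(A)\cong\W(A)$. Here the last isomorphism is multiplication by a power of $u$. Since $\Lt^s(A)[1/2]=0$, the map $\res\colon\GW^{[n]}_i(A)\to\K_i(A)^{(n)}$ is an isomorphism after inverting $2$. As $\W(A)$ is killed by $2$, it remains to prove the theorem after localising at $2$, which we do from now on. Multiplying by a power of $u$, we may assume that $n=i$ or $n=i+1$.

Let $C$ be the cofibre of $f$. By Proposition \ref{prop:local} it is rational and $C\gf=0$. Thus $\pi_{i-n+n\alpha}C=D_i^{(n)}$, the $(-1)^n$-eigenspace of $D_i:=\pi_i^eC=\K_i(A)/M_i$. By (\ref{Borel}), each homotopy group of $S[u^{-1}]$ is the sum of a free $\Z_{(2)}$-module and an $\F_2$-vector space. It receives no non-zero map from a $\Q$-vector space, so there are short exact sequences
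\begin{equation}\label{ses}
0\to\pi_{i-n+n\alpha}S[u^{-1}]\to\GW^{[n]}_i(A)\to D_i^{(n)}\to0 .
\end{equation}

Suppose that $n=i+1$. The left term is zero by (\ref{Borel}), so $\GW^{[n]}_i(A)$ is rational. It therefore maps isomorphically to $(\K_i(A)\otimes\Q)^{(n)}$. This isomorphism factors through the subgroup $\K_i(A)^{(n)}$, so all three groups agree.

Suppose that $n=i$. The left term of (\ref{ses}) is then $\pi_{i\alpha}S$. By Lemma \ref{lem:split} it is $M_i\times_{M_i/2}\Fil^i$. Here $\Fil^i\subset\W(A)$ has as a basis the Pfister forms of the sets $\mathcal B_q$ with $q\geq i$. In particular $\Fil^1=I$ and $\Fil^i\subset I^i$. Since $D_i^{(i)}$ is divisible, we have
\begin{equation}\label{div}
\GW^{[i]}_i(A)=\pi_{i\alpha}S+2\GW^{[i]}_i(A).
\end{equation}
Hence $\Fil^i$ is the image of $\GW^{[i]}_i(A)$ under $\Phi$. The filtration is therefore multiplicative, and $\Fil^i=I^i$.

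By (\ref{div}) again, the isomorphism $\K_i(A)/2=M_i/2\cong I^i/I^{i+1}$ of Lemma \ref{lem:split} sends $\res(y)$ to $\Phi(y)$ for every $y\in\GW^{[i]}_i(A)$. In particular it sends every symbol to its Pfister form, so it does not depend on our choices. We obtain a natural map
\[
(\res,\Phi)\colon\GW^{[i]}_i(A)\longrightarrow\K_i(A)^{(i)}\times_{I^i/I^{i+1}}I^i .
\]
The target maps to $D_i^{(i)}$ with kernel $M_i\times_{M_i/2}I^i$. Comparison with (\ref{ses}) shows that $(\res,\Phi)$ is an isomorphism.
\end{proof}

This also gives the statement about $\K^{MW}_i(k)$ in the introduction. By Theorem \ref{A}, the kernel and cokernel in question are those of $\K^M_i(k)\to\K_i(k)^{(i)}$. The image of $\K^M_i(k)$ has no $2$-torsion, so the cokernel is an eigenspace in the cokernel of $\K^M_i(k)\to\K_i(k)$. Both groups are therefore uniquely $2$-divisible by \cite{GL}.

\section{Real TR and the Milnor-Witt de Rham-Witt groups}\label{sec:TRR}

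We use the conventions of \cite[\S1]{Dotto}. Thus $\THR(A)$ is a commutative ring $O(2)$-spectrum, $D_{2^n}$ is the dihedral group of order $2^{n+1}$, and $\TRR^{n+1}(A)=\THR(A)^{C_{2^n}}$. The limit over the maps $R$ is $\TRR(A)$. These spectra are connective, and $R$ is surjective on $\pi_0$ because its fibre is connective. We also write $\alpha$ and $\rho$ for the representations of $D_{2^n}$ inflated from $D_{2^n}/C_{2^n}=\Z/2$.

For a regular $\F_2$-algebra $A$, the theorems of Hesselholt \cite[Theorem B]{Hes} and Popescu give
\begin{equation}\label{Hes}
\pi_\ast\TR^{n+1}(A)=\W_{n+1}\Omega^\ast_A[x_n],\qquad|x_n|=2.
\end{equation}
The class $x_n$ comes from $\F_2$. It satisfies $Fx_n=x_{n-1}$, and $Rx_n$ is divisible by $2$.

\subsection{The real TR of $\F_2$}

By \cite[Theorem 5.15]{DMPR}, we have $\THR(\F_2)\simeq\bigoplus_{j\geq0}\Sigma^{j\rho}\EM{\F_2}$. The following facts are from \cite[\S4]{DMP}. The second is also the case $k=\F_2$ of the calculation in \cite[\S2.1]{Dotto}.
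\begin{enumerate}
\item $\TRR(\F_2)\simeq\EM{\Z_2}$, and the Mackey functor $\underline\pi_0\TRR^{n+1}(\F_2)$ is constant with value $\Z/2^{n+1}$.
\item The $\F_2$-vector space $\pi_m\TRR^{n+1}(\F_2)\gf$ has dimension $m+1$. For $m=1$ it has a basis $e,e'$ which is swapped by the Weyl automorphism $\sigma$, and $F(e+e')=e+e'$.
\end{enumerate}
By i), $\TRR^{n+1}(A)$ and $\TRR(A)$ are $\EM\Z$-algebras for every $\F_2$-algebra $A$.

\begin{prop}\label{prop:F2}
There is a unique class $\bar x_n\in\pi_\rho\TRR^{n+1}(\F_2)$ which restricts to $x_n$. Its powers induce an equivalence
\[\bigoplus_{j\geq0}\Sigma^{j\rho}\EM{\Z/2^{n+1}}\simeq\TRR^{n+1}(\F_2),\]
and $\res\colon\pi_\rho\TRR^{n+1}(\F_2)\to\pi_2\TR^{n+1}(\F_2)$ is an isomorphism.
\end{prop}

\begin{proof}
Write $T=\TRR^{n+1}(\F_2)$, and let $Y$ be the fibre of $T\to\EM{\Z/2^{n+1}}$. The underlying spectrum of $Y$ is $2$-connective and $Y\gf$ is $1$-connective. Thus $\Sigma^{-\rho}Y$ is connective, and $\Phi\colon\pi_\rho Y\to\pi_1Y\gf$ is surjective.

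The kernel of $\pi_1T\gf\to\pi_1\EM{\Z/2^{n+1}}\gf=\F_2$ is non-zero and stable under $\sigma$, so it contains $e+e'$. Hence there is $y\in\pi_\rho T$ with $\Phi(y)=e+e'$. Then $F^ny$ is non-zero in $\pi_\rho\THR(\F_2)$, and this group restricts isomorphically to $\pi_2\THH(\F_2)$. It follows that $\res(y)$ generates $\pi_2^eT=\Z/2^{n+1}$. We let $\bar x_n$ be an odd multiple of $y$ which restricts to $x_n$.

Choose a map $\EM{\Z/2^{n+1}}\to T$ extending the unit, and multiply it by the powers of $\bar x_n$. The sum of these maps is an underlying equivalence by (\ref{Hes}), hence an equivalence on Tate constructions. The homotopy groups of the geometric fixed points of the source inject into those of its Tate construction. The map is therefore injective on the homotopy groups of the geometric fixed points. In degree $m$ both sides have dimension $m+1$, so it is an equivalence. Finally, $\pi_{j\rho}\EM M=0$ for $j\neq0$, which gives the statement about $\res$ and the uniqueness of $\bar x_n$.
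\end{proof}

\subsection{A vanishing range for regular algebras}

Let $X_n(A)$ be the cofibre of $\bar x_n\colon\Sigma^\rho\TRR^{n+1}(A)\to\TRR^{n+1}(A)$. For regular $A$, its underlying homotopy groups are $\W_{n+1}\Omega^\ast_A$ by (\ref{Hes}). We will verify that it satisfies the hypothesis of Lemma \ref{lem:range} ii), starting with polynomial algebras.

\begin{lemma}\label{lem:poly}
If $A=\F_2[t_1,\dots,t_r]$, then $\pi_{a+b\alpha}X_n(A)=0$ for all $n\geq0$, $a\geq0$ and $b>r$.
\end{lemma}

\begin{proof}
For $r=0$ we have $X_n(A)\simeq\EM{\Z/2^{n+1}}$, and the claim is part of (\ref{HM}). Assume the claim for $A$, and consider $A[t]$.

The dihedral bar construction is monoidal, so $\THR(A[t])\simeq\THR(A)\otimes B^{di}(\mathbb N)_+$. The $O(2)$-space $B^{di}(\mathbb N)$ is the disjoint union of the symmetric powers of the circle. For $m\geq1$, the $m$-th symmetric power retracts equivariantly onto the space $S^1/C_m$ of regular $m$-gons. Let $G=D_{2^n}$, and let $E$ be the cofibre of $\bar x_n$ on the $G$-spectrum $\THR(A)$. Then
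\[
\pi_{a+b\alpha}X_n(A[t])=\pi_{a+b\alpha}X_n(A)\oplus\bigoplus_{m\geq1}\pi^G_{a+b\alpha}\big(E\otimes(S^1/C_m)_+\big).
\]

Fix $m$, and let $2^v=\gcd(m,2^n)$. The $G$-orbit of the base point of $S^1/C_m$ is $G/D$, where $D=D_{2^v}$. Its complement is a union of arcs which $G$ permutes transitively. The stabiliser $D'$ of an arc is generated by $C_{2^v}$ and by a reflection which flips the arc. This gives a cofibre sequence
\[G/D_+\to(S^1/C_m)_+\to G_+\wedge_{D'}S^\alpha,\]
and by the Wirthm\"uller isomorphism an exact sequence
\[
\pi^{D}_{a+b\alpha}E\longrightarrow\pi^G_{a+b\alpha}\big(E\otimes(S^1/C_m)_+\big)\longrightarrow\pi^{D'}_{a+(b-1)\alpha}E .
\]
The group $D'$ is conjugate to $D$ by a rotation in $O(2)$. The restriction of $\bar x_n$ to $D$, and the conjugate of its restriction to $D'$, both have underlying class $x_v$. By Proposition \ref{prop:F2} they are equal to $\bar x_v$. The outer groups are therefore $\pi_{a+b\alpha}X_v(A)$ and $\pi_{a+(b-1)\alpha}X_v(A)$. Both vanish for $a\geq0$ and $b>r+1$.
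\end{proof}

We call a map $A\to B$ of $\F_2$-algebras relatively perfect if it is flat and its relative Frobenius is an isomorphism. Its cotangent complex then vanishes. The next lemma is a real version of \'etale base change for $\TR$.

\begin{lemma}\label{lem:bc}
Let $A\to B$ be a relatively perfect map of $F$-finite regular $\F_2$-algebras. Let $G=D_{2^n}$ and $R_A=\pi_0^G\THR(A)$. There are a flat $R_A$-algebra $R'$ and a map $R'\to R_B$ such that
\[
R'\otimes_{R_A}\pi^G_\ast(\THR(A)\otimes Y)\longrightarrow\pi^G_\ast(\THR(B)\otimes Y)
\]
is an isomorphism for every $G$-spectrum $Y$. If $B$ is faithfully flat over $A$, then $R'$ is faithfully flat over $R_A$.
\end{lemma}

\begin{proof}
\emph{Geometric fixed points.} Let $H$ be a subgroup of $G$. By the real cyclotomic structure, $\THR(A)^{\phi H}$ is $\THH(A)$ if $H$ consists of rotations, and is $\THR(A)\gf$ otherwise. In the first case its homotopy ring is $\Omega^\ast_A[x_0]$. In the second case it is the spectrum $\EM A\gf\otimes_{\mathrm HA}\EM A\gf$, where $A$ acts on $\pi_\ast\EM A\gf=A[w]$ through the Frobenius \cite[\S1.2]{DMP}. The Frobenius of $A$ is flat by Kunz's theorem, so the homotopy ring is $(A\otimes_{A^2}A)[w_1,w_2]$.

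Write $Q_H(A)=\pi_0\THR(A)^{\phi H}$, which is $A$ or $A\otimes_{A^2}A$. It surjects naturally onto $A$. The kernel is nilpotent, since it is generated by finitely many elements of square zero. We have $B\otimes_{B^2}B=B\otimes_A(A\otimes_{A^2}A)$ and $\Omega^\ast_B=B\otimes_A\Omega^\ast_A$. Hence in both cases $Q_H(B)$ is a flat $Q_H(A)$-algebra lifting $B$, and
\begin{equation}\label{geombc}
\pi_\ast\THR(B)^{\phi H}=Q_H(B)\otimes_{Q_H(A)}\pi_\ast\THR(A)^{\phi H}.
\end{equation}

\emph{Nilpotence.} A natural ring endomorphism of the identity functor on $F$-finite regular $\F_2$-algebras is given by an additive and multiplicative polynomial. It is therefore a power of the Frobenius. Using this, we show by induction on $H$ that the surjection
\[\epsilon_H\colon\pi_0^H\THR(A)\to Q_H(A)\to A\]
has nilpotent kernel. The kernel of the first map is the sum of the images of the transfers from the subgroups $K$ of index $2$ in $H$. For $g\in H\setminus K$, Frobenius reciprocity gives
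\[
\tran(y_1)\cdots\tran(y_m)=\tran\big(y_1(y_2+gy_2)\cdots(y_m+gy_m)\big).
\]
By induction, $\epsilon_K$ identifies $A$ with the reduction of $\pi_0^K\THR(A)$. The element $g$ acts on $A$ by a natural automorphism, hence trivially. So each $y_i+gy_i$ lies in the nilpotent ideal $\ker\epsilon_K$. The image of each transfer is therefore a nilpotent ideal, and so is $\ker\epsilon_H$.

\emph{Base change.} The cotangent complex of $A\to B$ vanishes, so $B$ lifts along $\epsilon_G$ to a flat and formally \'etale $R_A$-algebra $R'$. It is faithfully flat if $B$ is. The map $R'\to B$ lifts to a map of $R_A$-algebras $R'\to R_B$.

Both sides of the map in the statement are homology theories in $Y$. By isotropy separation, it suffices to show that the maps
\[R'\otimes_{R_A}\pi_\ast\THR(A)^{\phi H}\to\pi_\ast\THR(B)^{\phi H}\]
are isomorphisms for all $H$. By (\ref{geombc}) we only need to treat $R'\otimes_{R_A}Q_H(A)\to Q_H(B)$. This is a map of flat $Q_H(A)$-modules, so we may reduce along the nilpotent extension $Q_H(A)\to A$. The composite $R_A\to Q_H(A)\to A$ is $\epsilon_G$ followed by a natural endomorphism of $A$, that is, by a power of the Frobenius. The reduction is therefore an iterate of the relative Frobenius of $A\to B$, which is an isomorphism.
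\end{proof}

\begin{prop}\label{prop:vanishing}
Let $A$ be an $F$-finite regular $\F_2$-algebra such that $\Omega^1_A$ has rank at most $r$. Then $\pi_{a+b\alpha}X_n(A)=0$ for all $n\geq0$, $a\geq0$ and $b>r$.
\end{prop}

\begin{proof}
The group vanishes exactly when multiplication by $\bar x_n$ on the homotopy of $\TRR^{n+1}(A)$ is surjective onto degree $a+b\alpha$ and injective into degree $a-1+b\alpha$. By Lemma \ref{lem:bc}, applied to representation spheres, this condition is preserved by relatively perfect maps and can be checked on a Zariski cover. Zariski locally, $A$ has a $2$-basis with at most $r$ elements. It is then relatively perfect over the polynomial algebra on this basis, and Lemma \ref{lem:poly} applies.
\end{proof}

\subsection{The splitting of TRR}

The group $S^1/C_{2^n}$, with its reflection, is the $\Z/2$-space $S^\alpha$. Its action on $\TRR^{n+1}(A)$ defines an operator $d\colon\pi_{q\alpha}\to\pi_{(q+1)\alpha}$. This lifts Connes' operator, which on the subring $\W_{n+1}\Omega^\ast_A$ of (\ref{Hes}) is the de Rham-Witt differential. We will use that the $2$-torsion of $\W_{n+1}\Omega^q_A$ is
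\begin{equation}\label{tors}
\W_{n+1}\Omega^q_A[2]=\ker R=V^n\Omega^q_A+dV^n\Omega^{q-1}_A.
\end{equation}
This is \cite[I.3.2 and I.3.4]{Ill} for smooth algebras, and it extends to regular ones by Popescu's theorem.

\begin{proof}[Proof of Theorem \ref{C}]
The statement about $\kr$ is Proposition \ref{prop:local}. Let $r$ be a bound for the rank of $\Omega^1_A$, so that $\W_{n+1}\Omega^q_A=0$ for $q>r$.

We first show that every element of $\W_{n+1}\Omega^q_A$ lifts to $\pi_{q\alpha}\TRR^{n+1}(A)$. For $q=n=0$, use the map $\EM A\to\THR(A)$. For $q=0$ and $n\geq1$, argue by induction on $n$: the map $R$ is surjective on $\pi_0$, and the kernel $V^nA$ of $R$ on $\W_{n+1}(A)$ lifts because $V$ is equivariant. The general case follows, since $\W_{n+1}\Omega^\ast_A$ is generated as a ring by $\W_{n+1}(A)$ and $d\W_{n+1}(A)$.

The homotopy groups of $\THR(A)$ are killed by $2$. By (\ref{tors}), every $2$-torsion element of $\W_{n+1}\Omega^q_A$ therefore has a lift $V^ny+dV^ny'$ which is killed by $2$. Lemma \ref{lem:maps} now provides a map
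\[
g\colon S=\bigoplus_{q=0}^r\Sigma^{q\alpha}\EM{\W_{n+1}\Omega^q_A}\longrightarrow\TRR^{n+1}(A)
\]
whose composite with the projection to $X_n(A)$ is an underlying equivalence. By Proposition \ref{prop:vanishing} and Lemma \ref{lem:range} ii), this composite is an equivalence. So $X_n(A)$ is split. The maps $\bar x_n^jg$ define a map $\bigoplus_j\Sigma^{j\rho}S\to\TRR^{n+1}(A)$ which is an equivalence modulo $\bar x_n$. Its cofibre $C$ is connective and satisfies $C\simeq\Sigma^\rho C$, hence is zero. This proves the first equivalence. It also shows that the homotopy of $X_n(A)$ is the quotient of that of $\TRR^{n+1}(A)$ by $\bar x_n$.

We pass to the limit. By Proposition \ref{prop:F2}, $R\bar x_n$ is a multiple of $2\bar x_{n-1}$. As $2^{n+1}=0$ in $\TRR^{n+1}(A)$, the ideals $(\bar x_n)$ form a pro-zero system. In each degree, the homotopy groups of $\TRR^{n+1}(A)$ and of $X_n(A)$ are thus isomorphic as pro-groups. The latter vanish in degrees $-1+b\alpha$ by (\ref{HM}). In degrees $b\alpha$ the transition maps are surjective, by Lemma \ref{lem:split} ii) and the surjectivity of $R$ on the de Rham-Witt complex. The Milnor sequence and Proposition \ref{prop:vanishing} now give
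\[
\pi_{a+b\alpha}\TRR(A)=0\qquad\text{if }a=-1,\text{ or if }a\geq0\text{ and }b>r .
\]
By (\ref{les}), the case $a=-1$ shows that $\pi_{q\alpha}\TRR(A)$ surjects onto $\pi_q\TR(A)=\W\Omega^q_A$. This group has no $2$-torsion by (\ref{tors}). Lemmas \ref{lem:maps} and \ref{lem:range} ii) give the second equivalence.
\end{proof}

\subsection{The Milnor-Witt de Rham-Witt groups and the trace}

\begin{proof}[Proof of Theorem \ref{D}]
For the first two isomorphisms we may assume that $A$ is smooth, by Popescu's theorem. The map $\TRR^{n+1}(A)\to X_n(A)$ is an isomorphism on $\pi_0$ of the geometric fixed points, and is surjective on $\pi_{q\alpha}$. The filtration of Lemma \ref{lem:split} for the split spectrum $X_n(A)$ is therefore a finite multiplicative filtration of the ring $\pi_0\TRR^{n+1}(A)\gf$. Its graded ring is $\W_{n+1}\Omega^\ast_A/2$, and $\Fil^1=J_n$. This graded ring is generated in degrees $0$ and $1$, so $\Fil^q=J_n^q+\Fil^{q+1}$. It follows that $\Fil^q=J^q_n$. Both isomorphisms now follow from Lemma \ref{lem:split} i).

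Let $A$ be $F$-finite. The map $\pi_{q\alpha}\TRR(A)\to\lim_n\tW_n\Omega^q_A$ respects the finite filtrations of Lemma \ref{lem:split} ii). On their quotients it induces the maps
\[
\W\Omega^q_A\to\lim_n\W_n\Omega^q_A\qquad\text{and}\qquad\W\Omega^{j}_A/2\to\lim_n(\W_n\Omega^{j}_A/2)\quad\text{for }j>q.
\]
These are isomorphisms, the latter because the $2$-torsion is pro-zero by (\ref{tors}).

Finally, let $k$ be an $F$-finite field. By \cite{HS} and \cite[\S1.3]{III}, $\kr(k)$ is the equivariant group completion used in \cite[Appendix A]{Dotto}. The construction given there provides an equivariant map $\kr(k)\to\TCR(k;2)$ which lifts the cyclotomic trace. Since $\TRR(k)$ is $2$-complete, we obtain a map
\[
\K^{MW}_q(k)^\wedge_2\cong\pi_{q\alpha}(\kr(k)^\wedge_2)\longrightarrow\ker(1-F)\subset\tW\Omega^q_k ,
\]
where the isomorphism is given by Proposition \ref{prop:local} and Lemma \ref{lem:split} i). This map and $F$ respect the filtrations of Lemma \ref{lem:split} ii). On their quotients, the trace induces
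\[
\K_q(k)^\wedge_2\to(\W\Omega^q_k)^{F=1}\qquad\text{and}\qquad\K_j(k)/2\to(\W\Omega^j_k/2)^{F=1}\quad\text{for }j>q.
\]
The maps of the second kind are isomorphisms for every $j$, by \cite[\S4]{GH} and \cite[Proposition 2.26]{CMM}. The first is a map of $2$-complete torsion-free groups. It is an isomorphism modulo $2$, because $(\W\Omega^q_k)^{F=1}/2$ injects into $(\W\Omega^q_k/2)^{F=1}$. Hence it is an isomorphism.

The associated graded group of $\ker(1-F)$ injects into the $F$-fixed points of the associated graded group of $\tW\Omega^q_k$. We have just seen that the trace maps isomorphically onto the latter. It is therefore an isomorphism onto $\ker(1-F)$ on associated graded groups, and the filtrations are finite.
\end{proof}

\begin{thebibliography}{DMPR21}

\bibitem[AKQ25]{AKQ} G. Angelini-Knoll, H. J. Kong and J. D. Quigley, \emph{Real syntomic cohomology}, arXiv:2505.24734.

\bibitem[BKS\O15]{BKSO} A. J. Berrick, M. Karoubi, M. Schlichting and P. A. \O stv\ae r, \emph{The homotopy fixed point theorem and the Quillen-Lichtenbaum conjecture in Hermitian K-theory}, Adv. Math. \textbf{278} (2015), 34--55.

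\bibitem[Car23]{Carlier} R. Carlier, \emph{Milnor-Witt K-theory and Witt K-theory of a field}, arXiv:2306.16985.

\bibitem[CDH$^+$II]{II} B. Calm\`es, E. Dotto, Y. Harpaz, F. Hebestreit, M. Land, K. Moi, D. Nardin, T. Nikolaus and W. Steimle, \emph{Hermitian K-theory for stable $\infty$-categories II: Cobordism categories and additivity}, arXiv:2009.07224.

\bibitem[CDH$^+$III]{III} The same authors, \emph{Hermitian K-theory for stable $\infty$-categories III: Grothendieck-Witt groups of rings}, arXiv:2009.07225.

\bibitem[CDH$^+$IV]{IV} The same authors, \emph{Hermitian K-theory for stable $\infty$-categories IV: Karoubi-Grothendieck-Witt theory}, arXiv:2611.13248.

\bibitem[CHN24]{CHN} B. Calm\`es, Y. Harpaz and D. Nardin, \emph{A motivic spectrum representing hermitian K-theory}, arXiv:2402.14136.

\bibitem[CMM21]{CMM} D. Clausen, A. Mathew and M. Morrow, \emph{K-theory and topological cyclic homology of henselian pairs}, J. Amer. Math. Soc. \textbf{34} (2021), 411--473.

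\bibitem[DMP24]{DMP} E. Dotto, K. Moi and I. Patchkoria, \emph{On the geometric fixed points of real topological cyclic homology}, J. Lond. Math. Soc. (2) \textbf{109} (2024), e12862.

\bibitem[DMPR21]{DMPR} E. Dotto, K. Moi, I. Patchkoria and S. P. Reeh, \emph{Real topological Hochschild homology}, J. Eur. Math. Soc. \textbf{23} (2021), 63--152.

\bibitem[Dot24]{Dotto} E. Dotto, \emph{An analogue of the Milnor conjecture for the de Rham-Witt complex in characteristic 2}, arXiv:2405.02054.

\bibitem[FP78]{FP} Z. Fiedorowicz and S. Priddy, \emph{Homology of classical groups over finite fields and their associated infinite loop spaces}, Lecture Notes in Math. 674, Springer, 1978.

\bibitem[GH99]{GH} T. Geisser and L. Hesselholt, \emph{Topological cyclic homology of schemes}, Proc. Sympos. Pure Math. \textbf{67} (1999), 41--87.

\bibitem[GL00]{GL} T. Geisser and M. Levine, \emph{The K-theory of fields in characteristic $p$}, Invent. Math. \textbf{139} (2000), 459--493.

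\bibitem[Hes96]{Hes} L. Hesselholt, \emph{On the $p$-typical curves in Quillen's K-theory}, Acta Math. \textbf{177} (1996), 1--53.

\bibitem[HKO11]{HKO} P. Hu, I. Kriz and K. Ormsby, \emph{The homotopy limit problem for Hermitian K-theory, equivariant motivic homotopy theory and motivic Real cobordism}, Adv. Math. \textbf{228} (2011), 434--480.

\bibitem[HS21]{HS} F. Hebestreit and W. Steimle, \emph{Stable moduli spaces of hermitian forms}, arXiv:2103.13911.

\bibitem[Ill79]{Ill} L. Illusie, \emph{Complexe de de Rham-Witt et cohomologie cristalline}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{12} (1979), 501--661.

\bibitem[Kat82]{Kato} K. Kato, \emph{Symmetric bilinear forms, quadratic forms and Milnor K-theory in characteristic two}, Invent. Math. \textbf{66} (1982), 493--510.

\bibitem[Ker10]{Kerz} M. Kerz, \emph{Milnor K-theory of local rings with finite residue fields}, J. Algebraic Geom. \textbf{19} (2010), 173--191.

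\bibitem[KR\O25]{KRO} H. Kolderup, O. R\"ondigs and P. A. \O stv\ae r, \emph{Hermitian K-theory and Milnor-Witt motivic cohomology over $\Z$}, preprint, 2025.

\bibitem[Mor04]{Morel} F. Morel, \emph{Sur les puissances de l'id\'eal fondamental de l'anneau de Witt}, Comment. Math. Helv. \textbf{79} (2004), 689--703.

\bibitem[Mrw19]{Morrow} M. Morrow, \emph{K-theory and logarithmic Hodge-Witt sheaves of formal schemes in characteristic $p$}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{52} (2019), 1537--1601.

\bibitem[Par23]{Park} D. Park, \emph{Syntomic cohomology and real topological cyclic homology}, arXiv:2311.06593.

\bibitem[Pop86]{Pop} D. Popescu, \emph{General N\'eron desingularization and approximation}, Nagoya Math. J. \textbf{104} (1986), 85--115.

\bibitem[Tho83]{Tho} R. W. Thomason, \emph{The homotopy limit problem}, Contemp. Math. \textbf{19} (1983), 407--419.

\end{thebibliography}
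\end{document}
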